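# Slow Decay of Large Solutions of the Defocusing Klein–Gordon Equation with Short Range Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider real solutions of $\Box u+u+|u|^{p-1}u=0$ in space dimension 3, for the short range powers $5/3<p<13-8\sqrt2$. We construct radial solutions which decay more slowly than the free rate $t^{-3/2}$. Their data lie in $H^s\oplus H^{s-1}$ for any given $s<3$, with any given polynomial weight. Their asymptotic states lie outside the critical weighted space. The small data scattering theory for these powers therefore does not extend to large data.

AMS Classification: Primary 35B40. Secondary 35L71, 35P25, 35Q31.

Key words: Klein–Gordon equation, time decay, asymptotic states, self-similar flows.

## 1. Introduction.

Our subject is the behaviour at large times of the solutions of the nonlinear Klein–Gordon equation
$$\Box u+u+f(u)=0,\qquad f(u)=|u|^{p-1}u .\tag{1.1}$$
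The unknown $u$ is a real function on $\mathbb R^{1+3}$, $\Box=\partial_t^2-\Delta$, and $1<p<5$. We write $\vec u=(u,\partial_tu)$ and $X^{s,\mu}=\langle x\rangle^{-\mu}(H^s\oplus H^{s-1})$. The equation is globally well posed in the energy space $X=X^{1,0}$.

Let $U(t)$ be the free group. Free solutions with data in $X^{s,\mu}$, $s>5/2$, $\mu>3/2$, are $O(t^{-3/2})$ uniformly in space. The interaction is accordingly of short range when $p>5/3$. In that case one asks two questions about solutions of (1.1) with regular and localized data.

**(1) Decay.** Does $u$ decay at the free rate?

**(2) Localization of the asymptotic state.** Does $U(-t)\vec u(t)$ converge in $X$ to a state $\vec u_+$ which is again localized? For $p<7/3$, the weight dictated by the scaling of the nonrelativistic limit is
$$\mu_c=2/(p-1)-3/2 .\tag{1.2}$$

For large data, decay at the free rate was proved by Morawetz and Strauss [14] for a class of nonlinearities containing the cubic one. Scattering in $X$ was obtained for $7/3<p<5$ by Brenner [2] and by Ginibre and Velo [6], and for $p=7/3$ by Cheng, Guo and Masaki [3].

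Below $7/3$ the theory concerns small data. It was developed by Strauss [18] for $p>2$, by Hayashi and Naumkin [7] for $p>9/5$, and by Georgiev and Lucente [4] for compactly supported data and the related nonlinearity $|u|^p$. Sasaki [15] has recently covered the remaining range $5/3<p\le9/5$. He proves that small data in $X^{5\mu_c/3,\mu_c}$ produce asymptotic states in the same space. To our knowledge, it was not known for any $p$ in $(5/3,7/3)$ whether the defocusing sign allows one to remove the smallness condition.

We show that both questions have a negative answer when
$$5/3<p<13-8\sqrt2=1.686\ldots\tag{1.3}$$
For any $s<3$ and any $\mu$, we construct a radial solution with data in $X^{s,\mu}$ such that $u(t,0)$ oscillates with an amplitude of exact order $t^{-\nu}$, where $\nu<1.47$, and such that $\vec u_+\notin X^{1,\mu_c}$. Since $5\mu_c/3<5/2$, the data can be taken in the space used in [15].

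The amplitude and the phase of the solution follow a self-similar expanding flow of a compressible gas, in a region $|x|\lesssim t^{1-\kappa}$. Dispersion is negligible there if $\kappa<1/2$. The flow which we construct passes through its sonic point if $\kappa$ slightly exceeds an explicit number $\kappa_*$. The upper bound in (1.3) is the condition $\kappa_*<1/2$.

Self-similar Euler flows were introduced into the study of defocusing equations by Merle, Raphaël, Rodnianski and Szeftel [12] [13], who obtained blow up in finite time for energy supercritical Schrödinger equations. Shao, Wei and Zhang treated complex and then real supercritical wave equations [16] [17]. As in [16], we construct an approximate solution of high order and solve backward in time. The two scale ansatz is that of Whitham [20] and Luke [11], and the use of hyperboloids goes back to Klainerman [9].

In our problem the singular time is infinite and the flow is an expanding one. We use profiles of high but finite regularity, with a uniform Lipschitz bound. We must also deal with the roughness of $f$ and with the parametric resonances of the linearized equation.

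Section 2 contains the construction of the profiles (Proposition 2.1). In Section 3 we turn them into approximate solutions of arbitrary order (Proposition 3.1). In Section 4 we bound the linearized evolution by a power of time which does not depend on that order (Proposition 4.1). In Section 5 we obtain exact solutions (Proposition 5.1) and the main result (Proposition 5.2).

The following conventions hold throughout. We assume (1.3) and set $\alpha=p-1$ and $\ell=4/\alpha$, so that $3+2\sqrt2<\ell<6$. Inside the light cone we use the coordinates
$$t=\tau\cosh r,\qquad |x|=\tau\sinh r,$$
and we write
$$\partial_0=\tau\partial_\tau,\qquad \Delta_0=\partial_r^2+2r^{-1}\partial_r,\qquad \Delta_H=\partial_r^2+2\coth r\,\partial_r .$$
We fix a smooth even function $\chi$ with $0\le\chi\le1$, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Constants written $C$, or implicit in $\lesssim$, $\asymp$ and $O$, may depend on all parameters. **The letter $M$ is reserved for constants which depend neither on the profile nor on the order of approximation.** The time beyond which an estimate holds may depend on both.

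## 2. The self-similar profile.

We shall look for solutions close to $\tau^{-3/2}e^a\sin(\tau-\varphi)$. Let
$$h=\tau^{-3\alpha/2}e^{\alpha a},\qquad c_0=\pi^{-1}\int_0^{2\pi}|\sin\theta|^{\alpha+2}d\theta .$$
At leading order, $\varphi$ and $a$ must satisfy the Euler system
$$2\partial_0\varphi+\tau^{-1}\varphi_r^2+c_0\tau h=0,\qquad 2\partial_0a+\tau^{-1}(\Delta_0\varphi+2\varphi_ra_r)=0.\tag{2.1}$$

Let $\kappa_*=2/(\ell-2\sqrt\ell+3)$. Then $0.487<\kappa_*<1/2$. For $\kappa_*<\kappa<1/2$ we set
$$\delta=1-2\kappa,\quad \gamma=\delta/\kappa,\quad \varepsilon_1=3\alpha/2-1,\quad \varepsilon_0=\varepsilon_1/\kappa,\quad \lambda=\tau^{-\kappa},\quad \xi=r/\lambda .$$
The first four numbers are positive, with $\delta<0.026$ and $\gamma,\varepsilon_0<0.07$. We seek solutions of (2.1) of the form
$$\varphi_0=\tau^\delta\Phi(\xi),\qquad a_0=\tfrac12(3-\ell\kappa)\log\tau+A(\xi),\qquad h_0=\lambda^2e^{\alpha A(\xi)}.\tag{2.2}$$
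In terms of $v=\kappa\xi+\Phi'$ and $c^2=c_0e^{\alpha A}/\ell$, the system becomes
$$vv'+\ell cc'+\delta v=\kappa(1-\kappa)\xi,\qquad v'+2v/\xi+\ell vc'/c=3W_0,\tag{2.3}$$
where $3W_0=(\ell+3)\kappa-3$. One recovers $\Phi$ from $2\delta\Phi=\kappa^2\xi^2-v^2-\ell c^2$. A dot will denote $\xi\partial_\xi$. We shall also need the function
$$J=-vv'-\delta v+(2v^2+\ell c^2)c'/c+2c^2/\xi .$$

**Proposition 2.1.** *For any integer $N\ge2$ there exist $\kappa>\kappa_*$, arbitrarily close to $\kappa_*$, and a solution (2.2) of (2.1) such that $\Phi$ and $A$ are even, of class $C^N$, and analytic except at one radius $\xi_s>0$. Furthermore:*

*(1) $|\Phi''|+|\Phi'/\xi|\le M$.*

*(2) The only positive zero of $c^2-v^2$ is $\xi_s$. At that point $v>0$, $(c^2-v^2)'<0$ and $J>N|(c^2-v^2)'|$.*

*(3) As $\xi\to\infty$, the functions $\xi^\gamma\Phi$, $\dot A$ and $\xi^{\gamma+\varepsilon_0}c^2$ have limits, the last of which is positive. Their derivatives of every positive order with respect to $\log\xi$ are $O(\xi^{-\varepsilon_0})$.*

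**Proof.** Let
$$W=v/\xi,\quad S=c^2/\xi^2,\quad Y=\dot c/c,\quad B=3(W_0-W),\quad d=S-W^2 .$$
Then (2.3) reads
$$\dot W+\ell WY=B,\qquad W\dot W+\ell SY=(1-\kappa+W)(\kappa-W),\qquad \dot S=2S(Y-1).\tag{2.4}$$
Eliminating $\dot W$ gives
$$\ell\,d\,Y=g(W)\equiv2W^2-\big((\ell+1)\kappa-2\big)W+\kappa(1-\kappa).\tag{2.5}$$
Thus $(W,S)$ solves an autonomous system. Its product with $d$ is a polynomial vector field $\mathcal X$.

**The node.** At $\kappa=\kappa_*$, the polynomial $g$ has the double root $W_*=(\kappa_*(1-\kappa_*)/2)^{1/2}>0.35$, at which $B=W_*-\delta$. For $\kappa$ slightly larger it has two simple roots. Let $W_2$ be the larger one. Then $W_2<W_0<\kappa$, and $0\le B<W$ on $[W_2,W_0]$.

The point $P_s=(W_2,W_2^2)$ is a zero of $\mathcal X$. In the coordinates $(W-W_2,d)$ the linearization there is
$$\begin{pmatrix}-Wg'&B\\ 2(1+1/\ell)W^2g'&-2W(W+B)\end{pmatrix}_{W=W_2}.$$
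The off-diagonal entries are positive, and so is the determinant $2W^2g'(W-B/\ell)$. The eigenvalues are therefore $-\mu_2<-\mu_1<0$. The components of the slow eigenvector have the same sign, and those of the fast one have opposite signs.

As $\kappa\to\kappa_*$, $g'(W_2)$ tends to zero and $n\equiv\mu_2/\mu_1$ tends to infinity. We choose $\kappa$ so that $n>N+1$ and $n$ is not an integer. By Poincaré's theorem, $\mathcal X$ is linear and diagonal near $P_s$ in suitable analytic coordinates $(x_1,x_2)$. We take $x_1$ to be the slow coordinate, and we orient both axes so that $d$ increases along them.

**The subsonic branch.** In the variables $(W,1/S)$, the point $(W_0,0)$ is a saddle with eigenvalues $-3$ and $2$. Its unstable manifold gives a solution for which $W$ and $c^2$ are analytic in $\xi^2$, with $c(0)>0$. Since $W-W_0\sim-W_0g(W_0)/(5S)$, this solution enters
$$\Omega_+=\{W_2<W<W_0,\ d>0\}.$$
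The field $\mathcal X$ points inward on the three sides of $\Omega_+$, and $S$ decreases when it is large. A zero of $\mathcal X$ with $d>0$ would have $B=\ell W$, so that $P_s$ is the only zero in $\overline\Omega_+$. In particular $\Omega_+$ contains no closed orbit.

By the Poincaré–Bendixson theorem the trajectory tends to $P_s$. It is not the fast trajectory, which does not lie in $\Omega_+$. Near $P_s$ it is therefore a curve $x_2=K_+x_1^n$, $x_1>0$.

**The supersonic branch.** Let $\Omega_-=\{W>W_2,\ 0<S<W_2^2\}$. In that set $Y<0$, so that $\dot S<-2S$. On the side $W=W_2$ we have $\dot W=B>0$. Hence $\Omega_-$ is invariant for increasing $\xi$. Along a trajectory in $\Omega_-$, $Y$ is bounded by (2.5), $S$ tends to zero, and $W$ tends to $\kappa$ by (2.4).

The point $(\kappa,0)$ is a sink with eigenvalues $-(2+\gamma)$ and $-(2+\gamma+\varepsilon_0)$. Thus $W-\kappa=O(\xi^{-2-\gamma})$, and $\xi^{2+\gamma+\varepsilon_0}S$ has a positive limit. Part (3) follows by differentiating the system and using the identity
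$$2\kappa(\gamma\Phi+\dot\Phi)=-\Phi'^2-\ell c^2 .$$

On the negative $x_2$ half axis we have $W>W_2$ and $d<0$. Hence $Y<0$, $S$ decreases away from $P_s$, and that half axis lies in $\Omega_-$. Consequently there is a trajectory $x_2=-K_-|x_1|^n$, $x_1<0$, with $K_->0$, which enters $\Omega_-$ inside an arbitrarily small neighbourhood of $P_s$. Along it $d<0$ and $W>1/4$. We continue the subsonic branch by this trajectory.

**The sonic point.** The two branches form a $C^{N+1}$ curve parametrized by $x_1$. The derivative of $\log\xi$ along it is $-d/(\mu_1x_1)$, which is of class $C^N$ and does not vanish. The solution therefore crosses $P_s$ at a finite $\xi_s$ and is $C^N$ there, with $\dot d=-\mu_1$. By (2.4),
$$\dot d=2(S+\ell W^2)Y-2(S+WB).\tag{2.6}$$
Using also $g'=W-B-\delta$, we find at $\xi_s$
$$J/\xi=Wg'+2(1+\ell)W^2Y=Wg'+2W(W+B)-\mu_1=\mu_2 .$$
Since $(c^2-v^2)'=-\mu_1\xi$ there, this proves Part (2).

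**Part (1).** Differentiating (2.5) gives
$$d\,\dot Y=\ell^{-1}g'(B-\ell WY)+2(S+WB)Y-2(S+\ell W^2)Y^2 .$$
Since $W>1/4$, the right hand side is negative for $|Y|\ge M$. For $\xi<\xi_s$ we have $d>0$ and $Y(0)=0$, so that $|Y|\le M$.

For $\xi>\xi_s$, $Y$ increases whenever $|Y|\ge M$. It can therefore not pass below $-M$. It cannot exceed $M$ either, since it is eventually negative.

The second equation in (2.4) now bounds $W$ in $\Omega_-$ by a constant $M$, and the first one bounds $\dot W$. Part (1) follows, because $\Phi'/\xi=W-\kappa$ and $\Phi''=W+\dot W-\kappa$. $\square$

## 3. The approximate solution.

Let $\mathcal F$ be the space of $C^1$ functions of $\theta$ with $z(\theta+\pi)=-z(\theta)$. Let $E$ be the space of $C^3$ functions in $\mathcal F$ such that $z(0)=0$ and $\int_0^{2\pi}z\sin\theta\,d\theta=0$. Every element of $\mathcal F$ has a unique decomposition
$$x_1\sin\theta+x_2\cos\theta+z''+z,\qquad z\in E,\tag{3.1}$$
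which depends on it continuously. The elements of $E$ vanish at the zeros of $\sin\theta$. Hence the map
$$z\mapsto f(\sin\theta+z)=f(\sin\theta)\,(1+z/\sin\theta)^p$$
is analytic from a neighbourhood of $0$ in $E$ to $\mathcal F$. For this reason the roughness of $f$ does not limit the order of the approximation.

Let $\varphi$, $a$, $\zeta$ be functions of $(\tau,r)$, even in $r$, the last one with values in $E$. We set
$$\Theta=\tau-\varphi,\qquad w=\sin\theta+\tau^{-1}\zeta,\qquad u=\tau^{-3/2}e^aw|_{\theta=\Theta}.\tag{3.2}$$
Write $\Box_0=\partial_\tau^2-\tau^{-2}\Delta_H$ and $Q(F,G)=F_\tau G_\tau-\tau^{-2}F_rG_r$. Primes on $w$ and $\zeta$ denote $\partial_\theta$. Then $\Box u+u+f(u)=\tau^{-5/2}e^aR|_{\theta=\Theta}$, where
$$\begin{aligned}\tau^{-1}R={}&Q(\Theta,\Theta)w''+w+hf(w)+\big(\Box_0\Theta+2Q(\Theta,a)\big)w'\\&+\big(\Box_0a+Q(a,a)-\tfrac34\tau^{-2}\big)w+2Q(\Theta,w')+2Q(a,w)+\Box_0w .\end{aligned}\tag{3.3}$$
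The principal part of $R$ is
$$\begin{aligned}R_0={}&\zeta''+\zeta+\tau hf(\sin\theta)+(2\partial_0\varphi+\tau^{-1}\varphi_r^2)\sin\theta\\&+\big(2\partial_0a+\tau^{-1}(\Delta_0\varphi+2\varphi_ra_r)\big)\cos\theta .\end{aligned}\tag{3.4}$$

**Definition 3.1.** The class $S^\sigma$ of symbols of order $\sigma$ consists of the functions $\lambda^\sigma F(\xi)$, with values in $\mathbb R$, $E$ or $\mathcal F$, such that $F$ is even, is analytic for $|\xi|\ne\xi_s$, and satisfies
$$(\xi\partial_\xi)^j(\xi^{-\sigma}F)=O(\xi^{-\varepsilon_0})\quad\text{as }\xi\to\infty,\ \text{ for all }j\ge1 .$$
The subclass $S_0^\sigma$ is obtained by requiring this also for $j=0$. The finite regularity at $\xi_s$ is counted separately.

Orders add under multiplication, and a product lies in the subclass if one of its factors does. The operator $\partial_0$ maps $S^\sigma$ into $S_0^\sigma$. Derivatives in $r$ occur in (3.3) only in even combinations, and each one lowers the order by 1.

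We have $\tau^{-1}\in S_0^{2+\gamma}$ and $r^2\in S^2$. By Proposition 2.1 and (2.1), $\varphi_0\in S^{-\gamma}$ and $\tau h_0\in S_0^{-\gamma}$, and the derivatives of $a_0$ behave like those of a symbol of order 0. Finally, let
$$\varrho=\min(1,|r|+\lambda).$$
For $r\le2$, an element of $S^\sigma$ is $O(\varrho^\sigma)$ and an element of $S_0^\sigma$ is $O(\tau^{-\varepsilon_1}\varrho^{\sigma-\varepsilon_0})$.

**Lemma 3.1.** *Let $\sigma>0$. Consider the linearization of (2.1) at the profile, with right hand sides in $S_0^{\sigma-\gamma}$ and $S_0^\sigma$ of class $C^j$, $2\le j\le N$. It has a solution $(\varphi,a)\in S^{\sigma-\gamma}\times S^\sigma$ of class $C^{j-1}$.*

**Proof.** With $\varphi=\lambda^{\sigma-\gamma}P(\xi)$ and $a=\lambda^\sigma Z(\xi)$, the system is
$$\begin{aligned}2vP'-2\kappa(\sigma-\gamma)P+4c^2Z&=F_1,\\ 2vZ'-2\kappa\sigma Z+P''+(2/\xi+\ell c'/c)P'&=F_2 .\end{aligned}\tag{3.5}$$
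Eliminating $Z$ gives
$$(c^2-v^2)P''+(J+2\kappa\sigma v)P'+J_1P=F_3,$$
with $J_1$ and $F_3$ of class $C^{j-1}$. The origin is a regular singular point with exponents $0$ and $-1$. There is thus an even analytic solution near the origin, and it extends to $[0,\xi_s)$.

In terms of $x=\xi-\xi_s$ the equation takes the form
$$xP''=n_0(x)P'+n_1(x)P+F_4(x).$$
The coefficients are $C^{j-1}$, and $n_0(0)>N$ by Proposition 2.1(2). In the variable $-\log|x|$ this is a damped equation for $P'$. Hence, for any solution on either side of $0$, both $P$ and $P'$ have limits at $0$, and the second limit is determined by the first.

Each differentiation of the equation lowers $n_0$ by 1. By induction, the derivatives of $P$ up to order $j$ have limits, all determined by that of $P$.

On the side $x>0$ the limit of $P$ can be prescribed. Indeed the homogeneous solution with $P(x_1)=1$ and $P'(x_1)=0$ has the limit $1+O(x_1)$, which is not zero for small $x_1$. We thereby obtain a $C^j$ continuation to all $\xi$.

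For large $\xi$, we use the first equation in (3.5) to eliminate $P'$ and $P''$ from the second. By Proposition 2.1(3), the pair $y=(\xi^{\gamma-\sigma}P,\xi^{-\sigma}Z)$ solves a system $\dot y=\mathcal Ay+\mathcal A_0$, where $\mathcal A$, $\mathcal A_0$ and all their logarithmic derivatives are $O(\xi^{-\varepsilon_0})$. This gives the symbol estimates. $\square$

**Proposition 3.1.** *Let $L\ge20$. There exist $\kappa$ arbitrarily close to $\kappa_*$, a number $\tau_0$, and $C^4$ functions $\varphi$, $a$, $\zeta$ defined for $\tau\ge\tau_0$ and even in $r$, such that for $r\ge0$ and $i+j\le4$*
$$|\partial_0^i\partial_r^j\varphi|+\|\partial_0^i\partial_r^j\zeta\|_E\lesssim\varrho^{-\gamma-j},\qquad |\partial_0^i\partial_r^ja|\lesssim\varrho^{-j}\quad(i+j\ge1),\tag{3.6}$$
$$h\asymp\tau^{-1-\varepsilon_1}\varrho^{-\gamma-\varepsilon_0}e^{-\alpha Lr}\lesssim\lambda^2,\tag{3.7}$$
$$|\varphi_{rr}|+|\varphi_r\coth r|\le M\tau,\tag{3.8}$$
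$$\|R\|_{\mathcal F}+\|\partial_rR\|_{\mathcal F}\lesssim\tau^{-L}.\tag{3.9}$$
*Moreover $\lambda^{-2}h(\tau,0)$ has a positive limit.*

**Proof.** Let $\eta=\varepsilon_1/6$ and $K=1+L/\eta$.

**The inner expansion.** We first work in $r\le2$ and look for finite sums
$$\varphi=\varphi_0+\sum\varphi_\sigma,\qquad a=a_0+\sum a_\sigma,\qquad \zeta=\zeta_0+\sum\zeta_\sigma,$$
with $\varphi_\sigma\in S^{\sigma-\gamma}$, $a_\sigma\in S^\sigma$ and $\zeta_\sigma\in S_0^{\sigma-\gamma}$. Here $\sigma>0$ runs over the additive semigroup generated by $\gamma$ and $2-\gamma$.

Apply Taylor's formula to $e^{\alpha(a-a_0)}$, to $f(w)$ and to $r\coth r$. This expands $R$ into symbols of increasing order, with remainders satisfying the corresponding bounds. All these symbols belong to the subclasses $S_0$, since each contains $\zeta$, $\tau h_0$, $\tau^{-1}$ or a derivative $\partial_0$.

In the decomposition (3.1), we say that a term has *level* $\sigma$ if it is a $\cos\theta$ component of order $\sigma$, or one of the other two components of order $\sigma-\gamma$.

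The terms of $R-R_0$ have the following orders. The term $\tau^{-1}(\Delta_Ha+a_r^2)w$ has order $\gamma$. The terms
$$\tau\varphi_\tau^2\sin\theta,\qquad (Q(\Theta,\Theta)-1)\zeta'',\qquad \tau h(f(w)-f(\sin\theta))$$
have order $2-\gamma$. All the others have order at least 2. Thus $R-R_0$ has level at least $\gamma$.

The terms of level 0 in $R$ vanish by (2.1), provided we define $\zeta_0\in S_0^{-\gamma}$ by
$$\zeta_0''+\zeta_0=-\tau h_0\big(f(\sin\theta)-c_0\sin\theta\big).$$

Suppose that all levels below $\sigma$ have been removed. Adding $(\varphi_\sigma,a_\sigma,\zeta_\sigma)$ changes $R$ by the linearization of (3.4) at the profile, modulo terms of level at least $\sigma+\gamma$. We remove the $\sin\theta$ and $\cos\theta$ components of level $\sigma$ by Lemma 3.1, and then the third component by the choice of $\zeta_\sigma$. After finitely many steps,
$$\|\partial_0^i\partial_r^jR\|_{\mathcal F}\lesssim\tau^{-\varepsilon_1}\varrho^{K-j}.\tag{3.10}$$
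This holds for $i+j\le1$, and for all $i,j$ in the region $\xi\ge2\xi_s$.

Each step loses at most three derivatives at $\xi_s$. The number of steps remains bounded as $\kappa\to\kappa_*$, because $\gamma$ has a positive limit. We can therefore fix $N$ in advance, in terms of $K$, so that all the functions obtained are $C^4$.

We extend them to all $r$ by replacing $(\varphi,a,\zeta)$ by $(\chi\varphi,\ \chi a-(1-\chi)L|r|,\ \chi\zeta)$, where $\chi=\chi(r)$. The estimate (3.10) remains true, and (3.6) and (3.7) hold.

The contribution of $\varphi_0$ satisfies (3.8) by Proposition 2.1(1). That of $\varphi_\sigma$ is $O(\tau(\lambda/\varrho)^{2+\gamma}\varrho^\sigma)$, which is $o(\tau)$ uniformly in $r$. The cut-off contributes $O(1)$. Hence (3.8) holds for large $\tau_0$.

**The outer correction.** In the region $r\ge\tau^{-\eta}$, let $T_n$ be the class of smooth functions with
$$\partial_0^i\partial_r^jF=O(\tau^{-n\varepsilon_1/2}\varrho^{K-j})\quad\text{for all }i,j .$$
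By (3.10), $R\in T_2$. Suppose that $R\in T_n$, with components $x_1,x_2,z$ in (3.1). We add to $\varphi$, $a$ and $\zeta$ respectively
$$\frac12\int_\tau^\infty x_1\frac{d\tau'}{\tau'},\qquad\frac12\int_\tau^\infty x_2\frac{d\tau'}{\tau'},\qquad -z .$$
These corrections lie in $T_n$. They cancel $R$ through the terms $2\partial_0\varphi\sin\theta$, $2\partial_0a\cos\theta$ and $\zeta''+\zeta$.

Every other term of $R$ contains a factor $\tau h$ or $\tau^{-1}$, and at most two derivatives in $r$. Its variation gains a factor $\tau^{-\varepsilon_1}\varrho^{-3}\le\tau^{-\varepsilon_1/2}$. The new $R$ therefore lies in $T_{n+1}$.

We iterate until $n\varepsilon_1\ge2L$, and we multiply the total correction by $1-\chi(\tau^\eta r)$. Then (3.9) holds for $r\ge2\tau^{-\eta}$. For $r\le2\tau^{-\eta}$ it follows from (3.10), which is preserved, and from the choice of $K$. The corrections belong to $T_2$ and do not affect the other statements. $\square$

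We let $\tilde u$ be the function $u$ in (3.2) multiplied by $1-\chi(\tau/\tau_0)$, and extended by zero to all of $t\ge0$. Note that $e^{-r}\le\tau/t$. By Proposition 3.1, $\tilde u$ is supported in $|x|\le t$ and is of class $C^3$ with bounded derivatives. With $q=f'(\tilde u)$, it satisfies
$$|\Box\tilde u+\tilde u+f(\tilde u)|\lesssim t^{-L},\qquad 0\le q\lesssim(\tau/t)^{\alpha L}.\tag{3.11}$$

## 4. The linearized equation.

We now study
$$(\Box+1+q)v=F,\tag{4.1}$$
where $F$ is real, radial, smooth and compactly supported, and $v$ is the finite energy solution which vanishes for large $t$. The potential $q$ has size $\tau^{\delta-1}$, so that a direct energy estimate would lose a factor $\exp(C\tau^\delta)$.

We first remove the nonresonant oscillations of $q$ (Lemma 4.2). At high frequency, we use the fact that the expansion carries each wave quickly through the resonances (Lemma 4.3). At low frequency, we use the energy of the linearized fluid (Lemma 4.4).

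Let $V=\tau^{3/2}(\sinh r)v$ and $G=\tau^{3/2}(\sinh r)F$, regarded as odd functions of $r\in\mathbb R$. We denote by $\|\cdot\|$ the norm in $L^2(dr)$, and we set
$$D=\tau^{-1}\partial_r,\qquad k=-iD,\qquad \omega=(1+k^2)^{1/2}.$$
Then $V_{\tau\tau}+\omega^2V+(q+\frac14\tau^{-2})V=G$. The function $\psi_0=\omega^{1/2}V+i\omega^{-1/2}V_\tau$ satisfies
$$(i\partial_\tau-\omega)\psi_0=\tfrac12\omega^{-1/2}\big(q+\tfrac14\tau^{-2}\big)\omega^{-1/2}(\psi_0+\bar\psi_0)+\frac{i\omega_\tau}{2\omega}\bar\psi_0-\omega^{-1/2}G,\tag{4.2}$$
where $\omega_\tau=-k^2/(\tau\omega)$. Up to the end of Lemma 4.4, $\tau$ is assumed large.

**Lemma 4.1.** *Let $n(k)$ be a multiplier such that $n''$ is the Fourier transform of an $L^1$ function of norm $n_2$. Then*
$$\big\|[n(k),g]\psi+i(Dg)\,n'(k)\psi\big\|\le n_2\,\|D^2g\|_\infty\|\psi\| .$$

**Proof.** In the variable $x=\tau r$, the commutator has the kernel $\check n(x-y)(g(y)-g(x))$. Expand $g(y)$ to first order at $x$, and apply Young's inequality to the remainder. $\square$

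We expand
$$p|\sin\theta|^\alpha=\sum_jp_je^{-2ij\theta},\qquad p_j=p_{-j}=O(\langle j\rangle^{-1-\alpha}).$$
Integration against $\cos^2\theta$ and $\sin^2\theta$ gives
$$p_0+p_1=c_0,\qquad p_0-p_1=(1+\alpha)c_0.\tag{4.3}$$
Let $g_j=\chi(j\lambda)he^{-2ij\Theta}$. By (3.6) and (3.7),
$$q+\tfrac14\tau^{-2}=\sum p_jg_j+O(\lambda^{2+\alpha}),$$
$$|D^ig_j|\lesssim\lambda^2(\langle j\rangle\lambda)^i\quad(i\le2),\qquad |i\partial_\tau g_j-2jg_j|\lesssim\langle j\rangle\lambda^4 .$$

We introduce the two scales
$$k_0=\tau^{-3/10},\qquad k_1=\tau^{-1/10}.$$
For $j\ge2$ let $\eta_j=\chi((\omega-j)/k_1)$ and $\tilde\eta_j=\chi((\omega-j)/2k_1)$. Let also $\eta_1=1$, and $\eta_j=0$ for $j\le0$. We define
$$\psi=\psi_0+\sum_jp_jg_j(A_j\psi_0+B_j\bar\psi_0),$$
$$A_0=0,\qquad A_j=-\frac1{4j\omega}\ \ (j\neq0),\qquad B_j=\frac{1-\eta_j}{4\omega(\omega-j)} .$$
Then $\|\psi-\psi_0\|\lesssim\lambda^2k_1^{-1}\|\psi_0\|$. Errors will be measured by
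$$\mathcal N=\|\min(|k|,k_0)\psi\|+\lambda\|\psi\|,\qquad \mathcal Z=\tau^{-3/4}\mathcal N+\|G\| .$$
A term $e$ is called *negligible* if $\|e\|\lesssim\mathcal Z$. Since $0.487<\kappa<1/2$, this is the case as soon as
$$\|e\|\lesssim\tau^{-5/4}\|\psi\|\qquad\text{or}\qquad\|e\|\lesssim\lambda^3k_0^{-2}\mathcal N.\tag{4.4}$$

**Lemma 4.2.** *Modulo negligible terms,*
$$(i\partial_\tau-\omega)\psi=\tfrac12p_0h\omega^{-1}\psi+\tfrac12p_1g_1\omega^{-1}\bar\psi+\mathcal S+\frac{i\omega_\tau}{2\omega}\bar\psi,\tag{4.5}$$
*where $\mathcal S=\frac12\sum_{j\ge2}p_j\tilde\eta_jg_j\omega^{-1}\eta_j\bar\psi$.*

**Proof.** By Lemma 4.1, the commutators of $g_j$ with $\omega^{-1/2}$ and with $\omega$ have norm $O(\langle j\rangle\lambda^3)$. Since $|j|\le2/\lambda$, we may replace the first term on the right of (4.2) by $\frac12\sum p_jg_j\omega^{-1}(\psi_0+\bar\psi_0)$, with an error $O(\lambda^{2+\alpha})\|\psi\|$.

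The multipliers $A_j$ and $B_j$ are $O(\langle j\rangle^{-1}k_1^{-1})$, and their time derivatives are $O(\tau^{-1}k_1^{-2})$. Hence
$$(i\partial_\tau-\omega)(\psi-\psi_0)=\sum p_jg_j\big(2jA_j\psi_0+2(j-\omega)B_j\bar\psi_0\big)+O\big(\lambda^3k_1^{-1}\|\psi\|+\|G\|\big).$$
This cancels the nonresonant terms. Replacing $\psi_0$ by $\psi$ in the remaining ones costs $O(\lambda^4k_1^{-1})\|\psi\|$.

Finally, $(1-\tilde\eta_j)g_j\eta_j=-[\tilde\eta_j,g_j]\eta_j$ has norm $O(j^2\lambda^4k_1^{-2})$, because $\tilde\eta_j'\eta_j=0$. Inserting the factors $\tilde\eta_j$ therefore costs $O(\lambda^{3+\alpha}k_1^{-2})\|\psi\|$. All these errors satisfy the first condition in (4.4). $\square$

We next separate low and high frequencies. Let $\Gamma$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-5]$ and to $1/2$ on $[5,\infty)$, with $\Gamma'>0$ on $[-4,4]$. Set
$$\chi_0=\chi(k/k_0),\qquad \chi_1=1-\chi_0-\sum_{j\ge2}j^{-2}\,\Gamma\Big(\frac{\omega-j}{k_1}\Big),\qquad \chi_2=1-\chi(2k/k_0).$$
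The sum in $\chi_1$ is a ghost weight in the sense of Alinhac [1], placed in frequency space. We have $\frac12(1-\chi_0)\le\chi_1\le1-\chi_0$. We write
$$\psi_<=\chi_0\psi,\qquad\psi_>=\chi_1\psi,\qquad\Pi=\|1_{|k|\ge k_0}\psi\|,$$
$$\Psi=\psi_>+p_1g_1B\bar\psi_>,\qquad B=\frac{\chi_2}{4\omega(\omega-1)} .$$
Then $\|\Psi-\psi_>\|\lesssim\lambda^2k_0^{-2}\|\psi_>\|$.

**Lemma 4.3.** *The function $\Psi$ satisfies*
$$\partial_\tau\|\Psi\|^2\ge-M\tau^{-1}\Pi^2-C\mathcal Z\Pi .$$

**Proof.** Apply $\chi_1$ to (4.5). By Lemma 4.1, its commutators with $h$ and $g_1$ produce terms which satisfy the second condition in (4.4).

The correction in $\Psi$ cancels the term $\frac12p_1g_1\omega^{-1}\bar\psi_>$. It produces the error
$$\|[\omega,g_1]B\bar\psi_>\|\lesssim(\lambda^3k_0^{-1}+\lambda^4k_0^{-2})\|\psi_>\|,$$
which is negligible since $k_0\|\psi_>\|\le\mathcal N$. Its other errors are $O(\lambda^2k_0^{-2}(\tau k_1)^{-1})\|\psi\|$ or negligible, and the former satisfy (4.4). Thus, modulo negligible terms,
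$$(i\partial_\tau-\omega)\Psi=\tfrac12p_0\omega^{-1/2}h\omega^{-1/2}\psi_>+\chi_1\mathcal S+i(\partial_\tau\chi_1)\psi+\frac{i\omega_\tau}{2\omega}\bar\psi_> .$$
The right hand side is $O((\tau k_1)^{-1})\|\psi\|$. In computing $\partial_\tau\|\Psi\|^2$ we may therefore pair it with $\psi_>$ instead of $\Psi$, at the cost of $C\mathcal Z\Pi$.

The first term does not contribute, by symmetry. The last term and the derivative of $\chi_0$ contribute at most $M\tau^{-1}\Pi^2$ in absolute value.

Since $-\omega_\tau\ge1/\tau$ for $\omega\ge1.9$, the derivative of the ghost weight contributes at least
$$C^{-1}(\tau k_1)^{-1}\sum j^{-2}\|\tilde\eta_j\psi\|^2 .$$
The contribution of $\mathcal S$ is $O(\lambda^2)\sum j^{-2}\|\tilde\eta_j\psi\|^2$. It is absorbed, because $\lambda^2\tau k_1=\tau^{\delta-1/10}$ tends to zero. $\square$

For the low frequencies we define
$$y=-ie^{i\Theta}\psi_<,\qquad b=e^a\sinh r,$$
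$$\mathcal B=D-Db/b,\qquad T=\partial_\tau+(D\varphi)D+\tfrac12D^2\varphi .$$
On odd functions $\mathcal B^*\mathcal B=-D^2+D^2b/b$, and $|D^2b/b|\lesssim\tau^{2\kappa-2}$ by (3.6). For a small constant $\epsilon>0$, depending on the profile, let
$$\mathcal E_<=\|\mathcal By\|^2+\alpha c_0\|h^{1/2}\,{\rm Re}\,y\|^2+\epsilon^2\tau^{2\kappa-2}\|y\|^2 .\tag{4.6}$$

**Lemma 4.4.** *For a suitable $\epsilon$,*
$$\partial_\tau\mathcal E_<\ge-M\tau^{-1}\mathcal E_<-k_0\big(M\tau^{-1}\Pi+C\mathcal Z\big)\mathcal E_<^{1/2}.$$

**Proof. Reduction to a Schrödinger equation.** Apply $\chi_0$ to (4.5), and note that $\chi_0\mathcal S=0$. We obtain
$$i\partial_\tau\psi_<=(1-\tfrac12D^2)\psi_<+\tfrac12(p_0h\psi_<+p_1g_1\bar\psi_<)+i(\partial_\tau\chi_0)\psi+e,\tag{4.7}$$
where both $e$ and $k_0^{-1}De$ are negligible.

For the replacement of $\omega$ by $1+k^2/2$ this follows from $k_0^3\le\tau^{-3/4}$. The terms containing $\omega^{-1}-1$ or $\omega_\tau$ are smaller. For the commutators with $g=h$ or $g_1$ it follows from Lemma 4.1, which gives in particular
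$$D[\chi_0,g]=[D\chi_0,g]-(Dg)\chi_0=(Dg)\,k\chi_0'+O(\lambda^4k_0^{-1}).$$

The $\sin\theta$ and $\cos\theta$ components of (3.3), together with (3.6) and (3.9), yield
$$2\varphi_\tau+(D\varphi)^2+c_0h-D^2b/b=O(\lambda^4),\qquad \beta\equiv Tb/b=O(\lambda^4).\tag{4.8}$$
Applying $D$ to either expression gives $O(\lambda^5)$. By (4.3) and (4.8), the equation (4.7) becomes
$$iTy=\tfrac12\mathcal B^*\mathcal By+\tfrac12\alpha c_0h\,{\rm Re}\,y+e^{i\Theta}\big((\partial_\tau\chi_0)\psi+e\big),\tag{4.9}$$
with a new $e$ having the same properties.

**The energy estimate.** The operator $T-\partial_\tau$ is antisymmetric. The first two terms on the right of (4.9) form the Hamiltonian vector field of the first two terms of (4.6), up to a constant factor, and so do not contribute to their derivative. What remains of that derivative comes from the source and from two commutators.

Since $\mathcal B=bDb^{-1}$, these commutators are
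$$[T,\mathcal B]=-(\tau^{-1}+D^2\varphi)\mathcal B-D\beta,$$
$$[T,h^{1/2}]=\tfrac\alpha4\big(2\beta-3\tau^{-1}-\tau^{-2}\Delta_H\varphi\big)h^{1/2}.$$
By (3.8) and (4.8), they contribute at most $M\tau^{-1}\mathcal E_<$.

Apart from the source,
$$|\partial_\tau\|y\|^2|\lesssim\lambda\|h^{1/2}{\rm Re}\,y\|\,\|y\| .$$
The last term in (4.6) therefore contributes at most $(2+C\epsilon)\tau^{-1}\mathcal E_<$. We take $C\epsilon\le1$.

Finally, the square root of the form (4.6), evaluated on $e^{i\Theta}z$ with $z$ odd, is at most $\|Dz\|+C\lambda\|z\|$. Since $\lambda=o(k_0)$, the source in (4.9) has size at most $k_0(M\tau^{-1}\Pi+C\mathcal Z)$ in that norm. $\square$

**Proposition 4.1.** *There exists $m_0$, independent of $L$, such that for $m\ge m_0$*
$$\|\tau^{m-3}v\|_{L^2(\tau\ge\tau_0)}\lesssim\|\tau^mF\|_{L^2(\tau\ge\tau_0)},\tag{4.10}$$
*where the norms are taken in space time.*

**Proof.** Let $\mathcal E=\mathcal E_<+k_0^2\|\Psi\|^2$. We claim that
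$$\mathcal N\lesssim\tau^\delta\mathcal E^{1/2},\qquad k_0\Pi\le M\mathcal E^{1/2}.\tag{4.11}$$
The first inequality follows from $\|D\psi_<\|\le\|\mathcal By\|+C\lambda\|y\|$ and $\lambda=\tau^\delta\tau^{\kappa-1}$.

For the second, let $y^\sharp=1_{|k|\ge k_0/2}\,y$. For large $\tau$ we have $\|\mathcal By^\sharp\|\le2\|Dy^\sharp\|$ and
$$\|Dy^\sharp\|^2\le|\langle\mathcal By,\mathcal By^\sharp\rangle|+C\tau^{2\kappa-2}k_0^{-1}\|y\|\,\|Dy^\sharp\| .$$
Hence $\|Dy^\sharp\|\le3\mathcal E^{1/2}$. Lemma 4.1, applied to $[\chi_2,e^{i\varphi}]$, then gives
$$k_0\|\chi_2\psi_<\|\le2k_0\|y^\sharp\|+C\lambda^2k_0^{-1}\|y\|\le M\mathcal E^{1/2},$$
because $\tau^\delta\lambda/k_0$ tends to zero. Since $\Pi\le\|\chi_2\psi_<\|+2\|\psi_>\|$, the claim follows.

Now $k_0\tau^{-3/4+\delta}=o(\tau^{-1})$. Lemmas 4.3 and 4.4 and (4.11) thus imply
$$\partial_\tau\mathcal E\ge-M\tau^{-1}\mathcal E-C\|G\|\mathcal E^{1/2}.$$
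We integrate backward from infinity and obtain
$$\|V(\tau)\|\le\|\psi_0(\tau)\|\lesssim\tau\int_\tau^\infty(\tau'/\tau)^M\|G(\tau')\|\,d\tau' .$$
This extends to all $\tau\ge\tau_0$ by Gronwall's inequality applied to (4.2).

For $m\ge M+1$, the right hand side is at most $C\tau^{3/2-m}\|\tau^mG\|_{L^2(d\tau\,dr)}$. Since $dx\,dt=4\pi\tau^3\sinh^2r\,dr\,d\tau$, this proves (4.10). $\square$

## 5. Existence and asymptotic behaviour of the solution.

From now on $m\ge\max(m_0,11)$, and $\tilde u$ is the approximate solution with $L=2m$. It is essential here that $m_0$ does not depend on $L$.

**Proposition 5.1.** *There exists a real radial finite energy solution $u=\tilde u+v$ of (1.1) such that*
$$\|\vec v(t)\|_X\le t^{4-m}\qquad\text{for }t\ge t_0,\tag{5.1}$$
*for some $t_0$. Given $s<3$ and $\mu\ge0$, if $m$ is large enough then $\vec u(t_0)\in X^{s,\mu}$ and $\|v(t)\|_\infty=O(t^{-2})$.*

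**Proof. Existence.** Let $v$ solve (4.1), with $F$ supported in $t\ge1$. By (3.11) and (4.10),
$$\|t^{m-3}qv\|_{L^2}\lesssim\|t^mF\|_{L^2}.$$
The free energy inequality then gives
$$\sup_{t\ge1}t^{m-4}\|\vec v(t)\|_X\lesssim\|t^mF\|_{L^2}.\tag{5.2}$$
By density, the map $F\mapsto v$ extends to all radial $F$ for which the right hand side is finite.

We have to solve (4.1) for $t\ge t_0$ with
$$F=-\big(\Box\tilde u+\tilde u+f(\tilde u)\big)-H(v),\qquad H(v)=f(\tilde u+v)-f(\tilde u)-qv .$$
We take $F=0$ for $t<t_0$. Since $f'$ is Hölder continuous of order $\alpha$, Sobolev's inequality gives
$$\|H(v_1)-H(v_2)\|_2\lesssim\big(\|v_1\|_{H^1}+\|v_2\|_{H^1}\big)^\alpha\|v_1-v_2\|_{H^1}.$$
Moreover $p(m-4)>m+1/2$. By (3.11) and (5.2), the resulting map is a contraction of the ball (5.1) when $t_0$ is large.

**Decay in space.** Let $\rho$ be large. By the local energy inequality for (1.1), the energy of $u$ in $|x|\ge\rho$ at time $t_0$ is at most its energy in $|x|\ge\rho/2$ at time $\rho/2$. There $\tilde u=0$, so that this energy is $O(\rho^{8-2m})$ by (5.1). Hence $\vec u(t_0)\in X^{1,m-5}$.

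**Regularity.** Suppose that $\|f(u(t))\|_{H^\sigma}\lesssim t^\Lambda$, with $0<\sigma\le2$ and $\Lambda\ge0$. Let $P_n$ be the dyadic projection at frequency $n\ge1$, and let $t_n=\max(t,n^\epsilon)$ for a small $\epsilon>0$. We write Duhamel's formula for $u$ between $t$ and $t_n$, and we use (5.1) at time $t_n$. Since $\tilde u$ is $O(t^{3/2})$ in $X^{3,0}$, we get
$$\|P_n\vec u(t)\|_X\lesssim n^{-2}t_n^{3/2}+t_n^{4-m}+n^{-\sigma}t_n^{\Lambda+1}.$$
Given $s'<1+\sigma$, we take $\epsilon$ small and then $m\ge4+2/\epsilon$. It follows that $\|\vec u(t)\|_{X^{s',0}}\lesssim t^{\Lambda+2}$.

We apply this three times. By energy conservation and Sobolev's inequality, $f(u)$ is bounded in $H^{1-\alpha/2}$, which gives $s'=8/5$. We then use
$$\|f(u)\|_{H^\sigma}\lesssim\|u\|_\infty^\alpha\|u\|_{H^\sigma},\tag{5.3}$$
first with $\sigma=8/5$, which gives $s'=2$, and then with $\sigma=2$, which gives any $s'<3$.

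For $0\le\sigma<p$, (5.3) is the standard fractional chain rule (see [5]). For $\sigma=2$ it follows from an integration by parts in the manner of [10]:
$$\int|u|^{2\alpha-2}(\partial_ju)^4=-\frac3{2\alpha-1}\int|u|^{2\alpha-2}u\,(\partial_ju)^2\,\partial_j^2u .$$
This is legitimate since $\alpha>1/2$, and it yields $\||u|^{\alpha-1}(\partial_ju)^2\|_2\lesssim\||u|^\alpha\partial_j^2u\|_2$.

The powers of $t$ obtained in these three steps do not depend on $m$. Interpolation with $\vec u(t_0)\in X^{1,m-5}$ and with (5.1) gives the last two statements of the proposition for large $m$. $\square$

The answer to the two questions of the introduction is contained in the next statement.

**Proposition 5.2.** *Let $5/3<p<13-8\sqrt2$, $1\le s<3$ and $\mu\ge0$. There exists a real radial solution $u$ of (1.1), with $\vec u(0)\in X^{s,\mu}$, which has the following properties.*

*(1) There exist $\nu<1.47$, $b_0>0$ and a continuous function $\vartheta$ with $\vartheta(t)/t\to1$, such that*
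$$u(t,0)=t^{-\nu}\big(b_0\sin\vartheta(t)+o(1)\big)\qquad\text{as }t\to\infty .$$
*In particular $t^{3/2}\|u(t)\|_\infty$ is unbounded.*

*(2) $U(-t)\vec u(t)$ converges in $X$ to a limit $\vec u_+$, and $\vec u_+\notin X^{1,\mu_c}$.*

**Proof.** We take the solution of Proposition 5.1. Neither conclusion is affected by moving the origin of time to $t_0$.

**Part (1).** At $x=0$ we have $\tau=t$ and $\tilde u=h^{1/\alpha}(\sin\Theta+O(\lambda^2))$. By Proposition 3.1, $\Theta=t+O(t^\delta)$ and $h^{1/\alpha}\sim b_0t^{-\nu}$ with $\nu=\ell\kappa/2$. This exponent can be taken arbitrarily close to
$$\ell/(\ell-2\sqrt\ell+3)<1.464 .$$
The contribution of $v$ is $O(t^{-2})$.

**Part (2).** Let $\sigma=(3/\kappa-\ell)/2$, so that $0<\sigma<1/5$. By (3.7),
$$|\tilde u|\lesssim t^{-3/2}(|x|/t)^{-\sigma}.$$
Together with (5.1), this gives $\|f(u(t))\|_2\lesssim t^{-3\alpha/2}$. That is integrable, so that $\vec u_+$ exists.

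Fix a small $\rho>0$. In the region $\rho/2\le|x|/t\le\rho$, Proposition 3.1 shows that for large $t$
$$\tilde u^2+(\partial_t\tilde u)^2\gtrsim h^{2/\alpha}\gtrsim t^{-3}\rho^{-2\sigma},$$
with constants independent of $\rho$. Since $3-2\sigma=2\mu_c-3\gamma$, it follows that
$$\liminf_{t\to\infty}\int_{|x|\le\rho t}(u^2+u_t^2)\,dx\gtrsim\rho^{2\mu_c-3\gamma}.\tag{5.4}$$
The same then holds for the free solution $U(t)\vec u_+$.

The energy of a finite energy free solution in $|x|\le\rho t$ converges to the energy carried by the frequencies $k$ with $|k|/\langle k\rangle\le\rho$ (see [8] [19]). Suppose that $\vec u_+\in X^{1,\mu_c}$. Its Fourier transform would then belong to $H^{\mu_c}\subset L^{6/(3-2\mu_c)}$. By Hölder's inequality that energy would be $O(\rho^{2\mu_c})$, which contradicts (5.4) as $\rho\to0$. $\square$

**Remark 5.1.** The solutions constructed here are asymptotically free in the energy norm. Whether this holds for all large localized data when $5/3<p<7/3$ is not decided by our argument. The method does not give $C_0^\infty$ data. It also says nothing about $p\ge13-8\sqrt2$, and we do not know whether that value is the true threshold for decay at the free rate.
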